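# A polynomial bound on the gap between maximal and generic tensor rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the largest rank of a real or complex tensor of format $n_1\times\cdots\times n_K$. Such a tensor has $N=\prod n_k$ entries and a rank one term has $D=1+\sum(n_k-1)$ parameters, so that the generic rank is at least $N/D$. For tensors of arbitrary order, the best general upper bound on the maximal rank has been essentially twice the generic rank.

We prove that every tensor has rank at most $N/D+O(D^{12})$, with a constant independent of the order. For instance, the maximal rank of a state of $K$ qubits is $2^K/(K+1)+O(K^{11})$. We then show that the ratio between the maximal and the generic rank tends to $1$, uniformly over all formats, when the product of all but the two largest sizes grows. For $n\times n\times n$ tensors, we show that the two ranks differ by $O(n)$.

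The main construction can be described by the tensorial lifting of convolutional linear networks, due to Malgouyres and Landsberg. A network with scattered supports, wrapped around a short cycle, provides rank one tensors whose tangent spaces fill the ambient space while their sum has small rank.

## 1. Introduction

### 1.1. The aim of the paper

The rank of a tensor is the least number of rank one tensors that add up to it. It measures the multiplicative complexity of a bilinear map, the number of components in a multi-way data model, and the number of product states needed to write a quantum state. A basic question, studied since the 1970s [3, 4, 14], is how large the rank can be in a given format.

Almost all complex tensors of a format have the same rank $r_{\rm gen}$, and this number is well understood. Special tensors can have larger rank. The maximal rank $r_{\max}$ is harder to bound because the tensors of rank at most $r$ do not form a closed set, so dimension counts say nothing about the exceptions. In arbitrary order, $r_{\max}$ has been known only up to a factor $2$ [5, 8].

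We remove this factor. Let $n_1\ge\dots\ge n_K\ge2$, with $K\ge3$, and set
$$N=n_1\cdots n_K,\qquad D=1+\sum_{k=1}^K(n_k-1),\qquad p=n_3\cdots n_K .$$

**Informal theorem (No tensor is much worse than a generic one).** *Over $\mathbb R$ and over $\mathbb C$, we have $N/D\le r_{\rm gen}\le r_{\max}$ and, with absolute constants,*
$$r_{\max}\le \frac ND+O(D^{12}),\qquad r_{\max}\le\bigl(1+O(p^{-1/28})\bigr)\frac ND .$$
*For the format $n\times n\times n$, we have $r_{\max}=n^2/3+\Theta(n)$.*

The first bound is polynomial in the sum of the sizes, whereas the ranks themselves grow exponentially with $K$. The second gives the leading term of the maximal rank along any sequence of formats with $p\to\infty$. This hypothesis cannot be dropped: for $n\times n\times2$, the complex generic and maximal ranks are $n$ and $\lfloor 3n/2\rfloor$ [14].

### 1.2. The considered networks

Malgouyres and Landsberg [16] write a product of linearly parameterized factors as a fixed linear operator applied to a rank one tensor. They call this the *tensorial lifting*. For a composition of convolutions, they show that the operator is injective exactly when the supports are *sufficiently scattered*, meaning that no two paths through the supports reach the same output position. The Haar network, whose supports are dilated from one layer to the next, is their deep example. Their purpose is the recovery of the factors, and they do not consider the maximal rank.

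Our construction can be described by the same lifting, but aims at surjectivity. We take a scattered network with dilated supports and wrap it around a cycle that is too short for it, so that a prescribed number of paths reach each output. This splits the tensor space into blocks of polynomial size. The Fourier modes of the cycle lift to rank one tensors. Their tangent spaces can be analyzed one block at a time, while their sum is confined to a single block and therefore has small rank.

### 1.3. Organization of the paper

Section 2 reviews earlier work and Section 3 fixes the notation. The argument is then organized as follows.

- Section 4 reduces the problem to finding a spanning family of tangent spaces at points whose sum has small rank.
- Section 5 defines *balanced* topologies, shows that they provide such families (Proposition 4), and constructs them (Proposition 5).
- Section 6 contains the two main results:
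  - the polynomial bound on the gap (Theorem 6);
  - the asymptotic equality of the two ranks (Theorem 7).
- Section 7 gives a gap of linear size for $n\times n\times n$ tensors (Theorem 8).

All proofs are gathered in Section 9.

## 2. Bibliography on generic and maximal ranks

### 2.1. $K=3$

After the work of Strassen [18], Lickteig [15] proved that the generic rank of $n\times n\times n$ tensors is $\lceil n^3/(3n-2)\rceil$ for $n\neq3$. The classical upper bound on the maximal rank is $n(n+1)/2$ [3, 4, 19].

The asymptotics of the maximal rank of three-way tensors is the subject of a recent preprint of Buczyński and Michałek [9], which is the closest work to ours. We have not been able to consult its full text. We therefore claim no priority for the leading term when $K=3$, and we do not compare Theorem 8 with their error term. Our main results concern arbitrary $K$.

### 2.2. $K\geq4$

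The generic rank of $(\mathbb C^2)^{\otimes K}$ is $\lceil 2^K/(K+1)\rceil$ [11]. Many other formats are treated in [1], and Blomenhofer and Casarotti [6] proved that $r_{\rm gen}\le N/D+D$ in every format.

Blekherman and Teitler [5] proved that $r_{\max}\le2r_{\rm gen}$ over both fields. Buczyński, Han, Mella and Teitler [8] improved this to $2r_{\rm gen}-1$ over $\mathbb C$, and to $2r_{\rm gen}-2$ when the last proper secant variety is a hypersurface. For $K$ qubits, these bounds leave an interval of length about $2^K/K$. The survey [7] discusses both ranks in connection with entanglement.

### 2.3. Ideas taken from earlier work

We use four existing ideas.

- Proposition 1 is the argument of [5], applied around a special tensor instead of a generic one. It is also close to the inclusion of secant varieties in the loci of high rank proved in [8].
- Proposition 2 is the stationarity argument of Ådlandsvik [2], Nenashev [17], and Blomenhofer and Casarotti [6], in a form that allows reducible modules.
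- Distributing points among the slices of one factor is standard for generic ranks [1, 18].
- Codes were used to control tangent spaces in [10, 12].

## 3. Notation and summary of the hypotheses

The field $\mathbb F$ is $\mathbb R$ or $\mathbb C$. Throughout, $K\ge3$ and $n_1\ge\dots\ge n_K\ge2$. We write $[m]=\{0,\dots,m-1\}$, denote coordinate vectors by $\delta_i$, and set $\mathrm e(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$.

Let $V_{\mathbb F}=\mathbb F^{n_1}\otimes\cdots\otimes\mathbb F^{n_K}$. The rank over $\mathbb F$ is $\operatorname{rk}_{\mathbb F}$ and its maximum on $V_{\mathbb F}$ is $r^{\mathbb F}_{\max}$. For $\mathbf h=(h_1,\dots,h_K)$, the Segre map and the image of its differential are
$$P(\mathbf h)=h_1\otimes\cdots\otimes h_K,\qquad \mathcal T(\mathbf h)=\sum_{k=1}^K h_1\otimes\cdots\otimes h_{k-1}\otimes\mathbb F^{n_k}\otimes h_{k+1}\otimes\cdots\otimes h_K .$$
We call $\mathcal T(\mathbf h)$ a tangent space, even when one of the $h_k$ is zero.

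A prime indicates that the first factor is omitted. Thus $P'(\mathbf x)$ and $\mathcal T'(\mathbf x)$ are defined for $\mathbf x=(x_2,\dots,x_K)$, and $D'=D-n_1+1$. Since $D'\le K(n_1-1)$, we have
$$D\ge(1+1/K)\,D'. \tag{1}$$

Let $I=[n_2]\times\cdots\times[n_K]$. A function $f:I\to\mathbb C$ is *additive* if it has the form $f(e)=\sum_{k\ge2}f_k(e_k)$. Additive functions form a space of dimension $D'$, which we equip with the norm $\|f\|^2=|I|^{-1}\sum_e|f(e)|^2$. Any orthonormal additive functions $f^1,\dots,f^w$ satisfy
$$\sum_{i=1}^w|f^i(e)|^2\le D'\qquad\text{for all }e\in I. \tag{2}$$
Indeed, for a full orthonormal basis the sum does not depend on the basis. It is therefore invariant under permutations of each $[n_k]$, hence constant, and its mean is $D'$.

A property holds for *general* parameters if it holds on a non-empty Zariski open set.

## 4. Facts on the Segre embedding and its tangent spaces

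**Standard Facts.**

1. **Elementary bounds.** We have $N/D\le r_{\rm gen}\le r_{\max}^{\mathbb F}\le N/n_1$. The first inequality counts parameters, the second holds because $V_{\mathbb F}$ is Zariski dense in $V_{\mathbb C}$, and the third decomposes a tensor into its fibers.
2. **Real parameters.** A non-empty Zariski open subset of a complex vector space meets every real form of that space. Tangent spaces at real points span $V_{\mathbb R}$ if and only if their complexifications span $V_{\mathbb C}$.
3. **Real parts.** The real part of a complex rank one tensor has real rank at most $K+1$. Indeed, for real $\mathbf a,\mathbf b$, the map $\tau\mapsto P(\mathbf a+\tau\mathbf b)$ is a polynomial of degree at most $K$. Its value at $\sqrt{-1}$ is thus a linear combination of its values at $0,\dots,K$.

**Proposition 1 (Sufficient condition for a bound on all ranks).** *Let $\mathbf h^1,\dots,\mathbf h^r$ have entries in $\mathbb F$ and satisfy $\sum_j\mathcal T(\mathbf h^j)=V_{\mathbb F}$. Then*
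$$r_{\max}^{\mathbb F}\le r+\operatorname{rk}_{\mathbb F}\Bigl(\sum_{j=1}^rP(\mathbf h^j)\Bigr).$$

See Section 9.1 for the proof. General points give the bound $2r_{\rm gen}$ of [5].

Special points can do much better. Take $K=2^m-1$ qubits and the coordinate tensors indexed by the Hamming code. The balls of radius one around the codewords partition $\{0,1\}^K$, so these $2^K/(K+1)$ tangent spaces span $V_{\mathbb F}$. The indicator of the code is a combination of $K+1$ real characters, each of rank one. Hence $r_{\max}^{\mathbb F}\le 2^K/(K+1)+K+1$ for these values of $K$. Perfect codes exist in very few formats, and the networks of Section 5 will replace them.

We also need to control sums of general translates of a subspace.

**Proposition 2 (General translates).** *Let a connected complex algebraic group $H$ act linearly and algebraically on a finite-dimensional space $U$. Let $L\subset U$ be a subspace of dimension $\ell\ge1$.*

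1. *Let $s\ge1$. If every submodule $U_0$ satisfies $\dim U_0\ge(s+\ell)\dim(L\cap U_0)$, then $s$ general translates of $L$ are in direct sum.*
2. *If $U$ is irreducible, then for some $s\le\dim U/\ell+\ell$, the sum of $s$ general translates of $L$ is $U$.*

See Section 9.2 for the proof.

## 5. The tensorial lifting of a cyclic network

Consider a convolutional linear network on $\mathbb Z_M$, with one layer for each $k=2,\dots,K$. Its *topology* is a family of maps $\alpha_k:[n_k]\to\mathbb Z_M$, which need not be injective. The kernel of layer $k$ is $\sum_i x_{k,i}\delta_{\alpha_k(i)}$. The topology is *symmetric* if $\alpha_k(n_k-1-i)=-\alpha_k(i)$ for all $k$ and $i$.

The tensorial lifting [16] expresses the convolution of all the kernels as $\mathcal AP'(\mathbf x)$, where
$$(\mathcal AT)_\chi=\sum_{e\in E_\chi}T_e,\qquad E_\chi=\Bigl\{e\in I:\ \sum_{k\ge2}\alpha_k(e_k)=\chi\Bigr\},\qquad\chi\in\mathbb Z_M .$$
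The scattering condition of [16] says that $|E_\chi|\le1$ for all $\chi$.

The transpose of $\mathcal A$ sends the Fourier mode $\chi\mapsto\mathrm e(u\chi/M)$ to the rank one tensor with factors $\bigl(\mathrm e(u\alpha_k(i)/M)\bigr)_i$. Let $\rho(u)$ denote entrywise multiplication by this tensor, acting trivially on the first factor. It acts factor by factor, so
$$P(\rho(u)\mathbf h)=\rho(u)P(\mathbf h),\qquad \mathcal T(\rho(u)\mathbf h)=\rho(u)\mathcal T(\mathbf h).$$
The space $V_{\mathbb C}$ is the direct sum of the blocks $V_\chi=\mathbb C^{n_1}\otimes\mathbb C^{E_\chi}$, and the projection onto $V_\chi$ is
$$\pi_\chi=\frac1M\sum_{u\in\mathbb Z_M}\mathrm e(-u\chi/M)\,\rho(u). \tag{3}$$

Consequently, the sum of the tangent spaces along the orbit of $\mathbf h$ contains every $\pi_\chi\mathcal T(\mathbf h)$, whereas the sum of the rank one tensors in the orbit lies in $V_0$. The following condition takes advantage of this.

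**Definition 3 (Balanced topology).** Let $s\ge1$ be an integer. A topology is *$s$-balanced* if, for every $\chi\in\mathbb Z_M$,

- **(B1)** $|E_\chi|\le sD$;
- **(B2)** $\sum_{e\in E_\chi}|f(e)|^2\ge(s+D')D'\,\|f\|^2$ for every additive function $f$.

The first condition limits the number of paths that reach an output. The second asks that an additive function be stably determined by its values on these paths.

**Proposition 4 (Rank bound from a balanced topology).** *If there is an $s$-balanced topology on $\mathbb Z_M$, then*
$$r_{\max}^{\mathbb C}\le n_1sM+sD.$$
*If the topology is also symmetric, then $r_{\max}^{\mathbb R}\le n_1sM+(K+1)sD$.*

See Section 9.3 for the proof.

Condition (B1) forces $n_1sM\ge N/D$. To come within a polynomial of equality, the sets $E_\chi$ must have almost exactly the same size, although there can be exponentially many of them. Dilated supports provide this precision. A few layers with random supports then provide (B2). Set
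$$\Lambda=3+\ln N,\qquad B_0=(10KD\Lambda^2)^2 .$$

**Proposition 5 (Existence of balanced topologies).** *Assume that $N/n_1\ge400K^2Dn_2B_0$. Then there are integers $s$ and $M$, and a symmetric $s$-balanced topology on $\mathbb Z_M$, such that*
$$s\le20Kn_2B_0\qquad\text{and}\qquad n_1sM\le \frac ND+2n_1s .$$

See Section 9.4 for the proof.

## 6. Guarantees on the maximal rank

**Theorem 6 (Polynomial gap).** *For every format, and for $\mathbb F=\mathbb R$ or $\mathbb C$,*
$$\frac ND\le r_{\rm gen}\le r_{\max}^{\mathbb F}\le\frac ND+4\cdot10^4\,K^4n_2D^3(3+\ln N)^4\le \frac ND+10^6D^{12}.$$

See Section 9.5 for the proof.

When all the sizes equal $n$, the theorem gives
$$r_{\max}^{\mathbb F}=\frac{n^K}{K(n-1)+1}+O\bigl(K^{11}n^4\ln^4n\bigr).$$
The exponent of $n$ in the error does not depend on $K$. For $n=2$, the error is $O(K^{11})$.

Theorem 6 gives no information when $N$ is a small power of $D$, as for $n\times n\times n\times n$. The next theorem includes these formats.

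**Theorem 7 (Asymptotic equality of the two ranks).** *There is an absolute constant $C$ such that, for every format and for $\mathbb F=\mathbb R$ or $\mathbb C$,*
$$r_{\max}^{\mathbb F}\le\bigl(1+Cp^{-1/28}\bigr)\frac ND,\qquad\text{where }p=n_3\cdots n_K .$$
*In particular, $r^{\mathbb F}_{\max}/r_{\rm gen}\to1$ along any sequence of formats in which the order or the third largest size tends to infinity.*

See Section 9.6 for the proof.

A real format can have several typical ranks, that is, ranks attained on a non-empty Euclidean open set. They all lie between $r_{\rm gen}$ and $r_{\max}^{\mathbb R}$ [5], so both theorems apply to each of them.

## 7. Application to cubic tensors

For three equal sizes, we combine convolutions on $\mathbb Z_q$ with kernels on $\mathbb Z_3$. Each short kernel varies with the position in the next factor. This variation makes the tangent directions independent in almost every block, and it keeps the rank of the sum linear in $q$.

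**Theorem 8 (Linear gap for cubic tensors).** *For the format $n\times n\times n$,*
$$r_{\max}^{\mathbb C}\le\frac{(n+2)(n+13)}3,\qquad r_{\max}^{\mathbb R}\le\frac{(n+2)(n+22)}3 .$$

See Section 9.7 for the proof.

Since $N/D>n^2/3+2n/9$, the maximal rank is $n^2/3+\Theta(n)$ over both fields.

## 8. Conclusion and perspectives

The maximal rank exceeds the parameter count by at most a fixed polynomial in $D$, whatever the order. It is asymptotic to that count as soon as $p\to\infty$. Both statements rest on spanning families of tangent spaces at points whose sum has small rank.

The constants are large, and we do not expect the exponents $12$ and $1/28$ to be optimal. The format $n\times n\times2$ shows that $r_{\max}-r_{\rm gen}$ can be of order $D$. Theorem 8 and the Hamming example suggest that it is always $O(D)$, but we have not proved this. Our results also leave open in which formats the two ranks are exactly equal.

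## 9. Appendices

### 9.1. Proof of Proposition 1

Let $R=\sum_jP(\mathbf h^j)$. The map $(\mathbf g^1,\dots,\mathbf g^r)\mapsto\sum_jP(\mathbf g^j)$ is a submersion at $(\mathbf h^1,\dots,\mathbf h^r)$, so its image contains a Euclidean neighborhood of $R$. For any $T\in V_{\mathbb F}$ and any small enough $\varepsilon>0$, the tensor $R+\varepsilon T$ therefore has rank at most $r$. We conclude by writing $T=\varepsilon^{-1}\bigl((R+\varepsilon T)-R\bigr)$. $\square$

### 9.2. Proof of Proposition 2

For $\gamma\in H^j$, let $S(\gamma)=\gamma_1L+\dots+\gamma_jL$. Let $d_j$ be its dimension for general $\gamma$, with $d_0=0$, and put $a_j=d_j+\ell-d_{j+1}$. Translating a general $(j+1)$-tuple by the inverse of one of its entries shows that $W(\gamma)=L\cap S(\gamma)$ has dimension $a_j$ for general $\gamma\in H^j$. Hence
$$0=a_0\le a_1\le\dots\le\ell,\qquad d_s=s\ell-\sum_{j<s}a_j .$$

**Claim.** *If $j\ge1$ and $a_j=a_{j+1}$, there is a submodule $U_0$, contained in $S(\gamma)$ for general $\gamma\in H^j$, such that $\dim(L\cap U_0)=a_j$ and $\dim U_0\le ja_j$.*

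For general $(\gamma_1,\dots,\gamma_{2j})$, inclusions between spaces of equal dimension give
$$W(\gamma_1,\dots,\gamma_j)=W(\gamma_1,\dots,\gamma_{j+1})=W(\gamma_2,\dots,\gamma_{j+1})=\dots=W(\gamma_{j+1},\dots,\gamma_{2j}).$$
Fixing the last $j$ entries, we find that $W(\gamma)$ is a fixed space $W$ for general $\gamma\in H^j$.

Let $U_0$ be the submodule generated by $W$. It is a finite sum of translates $\eta W$. Since $S(\eta\gamma)=\eta S(\gamma)$, each of these translates lies in $S(\gamma)$ for general $\gamma$, and so does $U_0$. It follows that $L\cap U_0=W$.

In $U/U_0$, the image of $L$ has dimension $\ell-a_j$ and meets the image of a general $S(\gamma)$ trivially. By translation and symmetry, the images of $j+1$ general translates of $L$ are in direct sum. Therefore $\dim U_0+j(\ell-a_j)=d_j\le j\ell$, which proves the claim.

**First statement.** If the sum is not direct, then $a_{s-1}>0$. The $\ell+1$ numbers $a_{s-1}\le\dots\le a_{s+\ell-1}$ lie in $\{1,\dots,\ell\}$, so $a_j=a_{j+1}>0$ for some $j\le s+\ell-2$. The claim gives $(s+\ell)a_j\le\dim U_0\le ja_j$, a contradiction.

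**Second statement.** Let $s_0=\lfloor\dim U/\ell\rfloor$. Since $(s_0+1)\ell>\dim U$, we have $a_{s_0}>0$. As above, $a_j=a_{j+1}>0$ for some $j\le s_0+\ell-1$. The submodule $U_0$ is then non-zero, so it equals $U$, and $j$ general translates span $U$. $\square$

### 9.3. Proof of Proposition 4

**Independence in one block.** Fix $\chi$ and write $E=E_\chi$. Let $L\subset\mathbb C^E$ be the space of restrictions of additive functions. By (B2), $\dim L=D'$.

The torus $H=\prod_{k\ge2}(\mathbb C^*)^{n_k}$ acts on $\mathbb C^E$, the element $\mathbf x$ acting by entrywise multiplication by $P'(\mathbf x)|_E$. The translate $\mathbf xL$ is $\mathcal T'(\mathbf x)|_E$. Distinct coordinates carry distinct characters of $H$, so the submodules are the coordinate subspaces $\mathbb C^F$ with $F\subset E$.

Let $w=\dim(L\cap\mathbb C^F)$. Choose orthonormal additive functions $f^1,\dots,f^w$ that vanish on $E\setminus F$. By (B2) and (2),
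$$w(s+D')D'\le\sum_{e\in F}\sum_{i=1}^w|f^i(e)|^2\le|F|\,D' .$$
Thus $|F|\ge(s+D')w$. By the first part of Proposition 2, a sum of $s$ general spaces $\mathcal T'(\mathbf x)|_E$ has dimension $sD'$.

**Filling one block.** The vectors $P'(\mathbf x)|_E$ span $\mathbb C^E$, so a general one enlarges any given proper subspace. By (B1),
$$sD'+(n_1-1)s=sD\ge|E| .$$
Hence, for general parameters $(\mathbf x^{i,\sigma})_{i\in[n_1],\sigma\in[s]}$ and for each $i\in[n_1]$,
$$\sum_\sigma\mathcal T'(\mathbf x^{i,\sigma})|_E+\sum_{i'\ne i}\sum_\sigma\mathbb C\,P'(\mathbf x^{i',\sigma})|_E=\mathbb C^E. \tag{4}$$
There are finitely many pairs $(i,\chi)$, so one choice of the parameters satisfies (4) for all of them.

Put $\mathbf h^{i,\sigma}=(\delta_i,\mathbf x^{i,\sigma})$ and $\mathcal S=\sum_{i,\sigma}\mathcal T(\mathbf h^{i,\sigma})$. Since
$$\mathcal T(\mathbf h^{i,\sigma})=\delta_i\otimes\mathcal T'(\mathbf x^{i,\sigma})+\mathbb C^{n_1}\otimes P'(\mathbf x^{i,\sigma}),$$
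equation (4) gives $\pi_\chi\mathcal S=V_\chi$ for every $\chi$.

**The orbits.** Consider the $n_1sM$ points $\rho(u)\mathbf h^{i,\sigma}$. By (3), the sum of their tangent spaces contains every $\pi_\chi\mathcal S$, so it is $V_{\mathbb C}$. The sum of their images under $P$ is
$$R=M\pi_0\Bigl(\sum_{i,\sigma}P(\mathbf h^{i,\sigma})\Bigr)\in\mathbb C^{n_1}\otimes\mathbb C^{E_0}.$$
This tensor has at most $|E_0|\le sD$ non-zero fibers, so $\operatorname{rk}_{\mathbb C}R\le sD$. Proposition 1 gives the complex bound.

**The real case.** We use the real form $\mathbb R^{n_1}$ in the first factor and, for $k\ge2$, the real form
$$\{x\in\mathbb C^{n_k}:\ x_{n_k-1-i}=\overline{x_i}\ \text{ for all }i\}\cong\mathbb R^{n_k}.$$
If the topology is symmetric, $\rho(u)$ preserves these forms. By Standard Fact 2, the parameters $\mathbf x^{i,\sigma}$ can be chosen in them. All the points are then real, their real tangent spaces span, and $R$ is real. Standard Fact 3 gives $\operatorname{rk}_{\mathbb R}R\le(K+1)sD$, and Proposition 1 applies again. $\square$

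### 9.4. Proof of Proposition 5

**Sizes.** Put $\varepsilon=1/(10K)$ and $c=20K$. Let $g\ge2$ be the least index such that $B=n_2\cdots n_g\ge B_0$. Then $B\le n_2B_0$. By the hypothesis,
$$Q=n_{g+1}\cdots n_K\ge400K^2D=2cD/\varepsilon .$$
Let $s=cB$, and let $M$ be the least odd integer with $M\ge Q/(cD)$. Then $s\le20Kn_2B_0$. From $M\le Q/(cD)+2$ we obtain $n_1sM\le N/D+2n_1s$ and
$$(1-\varepsilon)cD\le Q/M\le cD. \tag{5}$$

**The scattered layers.** Set $Q_{g+1}=1$ and $Q_{k+1}=n_kQ_k$. Since $2$ is invertible modulo $M$, we can define
$$\alpha_k(i)=\Bigl(i-\frac{n_k-1}2\Bigr)Q_k\in\mathbb Z_M\qquad\text{for }k>g.$$
These maps are symmetric. We identify $e\in I$ with the pair $(b,y)$, where $b=(e_2,\dots,e_g)$ and $y=\sum_{k>g}e_kQ_k\in[Q]$. For $k>g$, we have $e_k=\lfloor y/Q_k\rfloor\bmod n_k$. This formula extends every additive function $f(b,y)$ to all $y\in\mathbb Z$.

**The random layers.** For $2\le k\le g$ and $i<(n_k-1)/2$, draw the values $\alpha_k(i)$ independently and uniformly in $\mathbb Z_M$. Define the other values by symmetry, the middle one being $0$ when $n_k$ is odd. Draw one more independent uniform element $\beta\in\mathbb Z_M$, and let $w_b\in[M]$ represent $\beta+\sum_{k=2}^g\alpha_k(b_k)$.

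Because $M$ is odd, $\alpha_k(i)-\alpha_k(i')$ is uniform whenever $i\ne i'$. So $w_b-w_{b'}$ is uniform modulo $M$ for $b\ne b'$. Moreover, $w_b$ is uniform conditionally on all the $\alpha_k$. The $w_b$ are therefore uniform and pairwise independent.

Up to a shift of their labels, the sets $E_\chi$ are the sets
$$E^z=\{(b,y)\in I:\ y+w_b\equiv z\pmod M\},\qquad z\in[M].$$
By (5), each has at most $B\lceil Q/M\rceil\le sD$ elements. So (B1) holds for every outcome. It remains to find one outcome for which (B2) holds for all $z$ at once.

**A representation that is stable under translation.** We construct vectors $\Phi(b,w)$, for $w\in\mathbb Z$, with $\|\Phi(b,w)\|_2^2\le\Lambda D'$ and with the following property. For every additive $f$ and every $m\in\mathbb Z$, there is a vector $v$ such that
$$f(b,m-w)=v^{\mathsf T}\Phi(b,w)\ \text{ for all }b,w,\qquad\|v\|_2^2\le\Lambda\|f\|^2. \tag{6}$$

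Write $f=f_0(b)+\sum_{k>g}f_k(e_k)$, where $f_0$ is additive in $b$ and each $f_k$ with $k>g$ has mean zero. Then $\|f\|^2=\|f_0\|^2+\sum_{k>g}\|f_k\|^2$. As a function of $y$, the term $f_k(e_k)$ has period $Q_{k+1}$, and its Fourier expansion is
$$\sum_{a\in[Q_{k+1}]}\hat f_k(a)\,\gamma_k(a)\,\mathrm e(ay/Q_{k+1}),$$
where
$$\hat f_k(a)=\frac1{n_k}\sum_{i\in[n_k]}f_k(i)\,\mathrm e(-ai/n_k),\qquad\gamma_k(a)=\frac1{Q_k}\sum_{u\in[Q_k]}\mathrm e(-au/Q_{k+1}).$$
The coefficient $\hat f_k(a)$ depends only on $a$ modulo $n_k$ and vanishes when $n_k$ divides $a$. Also, $\sum_{a\in[n_k]}|\hat f_k(a)|^2=\|f_k\|^2$.

If $\theta$ is the distance from $a/Q_{k+1}$ to $\mathbb Z$, then $|\gamma_k(a)|\le\min\bigl(1,1/(2Q_k\theta)\bigr)$. When $a$ runs over one residue class modulo $n_k$, the points $a/Q_{k+1}$ are spaced by $1/Q_k$ on the circle. For each integer $l\ge0$, at most two of them satisfy $l\le Q_k\theta<l+1$. Hence, for every residue $a_0$,
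$$\sum_{a\equiv a_0\ (\mathrm{mod}\ n_k)}|\gamma_k(a)|\le2+\sum_{l=1}^{Q_k}\frac1l\le\Lambda. \tag{7}$$

We let $\Phi(b,w)$ have two groups of coordinates:

- the values at $b$ of an orthonormal basis of the additive functions of $b$;
- the numbers $|\gamma_k(a)|^{1/2}\mathrm e(-aw/Q_{k+1})$, for $k>g$ and $a\in[Q_{k+1}]$ not divisible by $n_k$.

By the argument for (2), the first group has squared norm $1+\sum_{k=2}^g(n_k-1)$. By (7), the second has squared norm at most $\Lambda\sum_{k>g}(n_k-1)$. So $\|\Phi(b,w)\|_2^2\le\Lambda D'$.

Substituting $y=m-w$ in the Fourier expansions gives $v$. Its first group of coordinates has squared norm $\|f_0\|^2$, and its coordinate $(k,a)$ has modulus $|\hat f_k(a)|\,|\gamma_k(a)|^{1/2}$. Another use of (7) proves (6).

**Choice of the outcome.** Consider the random matrix
$$\Delta=\sum_b\Bigl(\Phi(b,w_b)\Phi(b,w_b)^*-\frac1M\sum_{w\in[M]}\Phi(b,w)\Phi(b,w)^*\Bigr).$$
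Its $B$ summands are centered and pairwise independent, so its expected squared Frobenius norm is at most $B(\Lambda D')^2$. Fix an outcome for which this norm is at most $\Lambda D'\sqrt B$. By (6) and $B\ge B_0$, every additive $f$ and every $m\in\mathbb Z$ then satisfy
$$\Bigl|\sum_b|f(b,m-w_b)|^2-\frac1M\sum_b\sum_{w\in[M]}|f(b,m-w)|^2\Bigr|\le\Lambda^2D'\sqrt B\,\|f\|^2\le\varepsilon B\|f\|^2. \tag{8}$$

**Verification of (B2).** Fix $z\in[M]$ and put $J=\lfloor Q/M\rfloor-1$. The pairs $(b,z+jM-w_b)$ with $1\le j\le J$ are distinct elements of $E^z$. As $j$ runs over $1,\dots,J$ and $w$ over $[M]$, the integer $z+jM-w$ takes each value of $\{z+1,\dots,z+JM\}$ once. This interval lies in $[Q]$ and omits fewer than $2M$ of its elements.

We sum (8) over $m=z+jM$ and bound the omitted terms by (2). This gives
$$\sum_{e\in E^z}|f(e)|^2\ge\Bigl(\frac{BQ-2MBD'}M-\varepsilon JB\Bigr)\|f\|^2\ge B\Bigl((1-\varepsilon)\frac QM-2D\Bigr)\|f\|^2 .$$
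By (5) and $2D=\varepsilon cD$, the right-hand side is at least $(1-3\varepsilon)sD\|f\|^2$. Finally, (1), $\varepsilon\le1/30$ and $D'\le\varepsilon s$ give
$$(1-3\varepsilon)sD\ge(1-3\varepsilon)(1+10\varepsilon)sD'\ge(1+\varepsilon)sD'\ge(s+D')D' .\qquad\square$$

### 9.5. Proof of Theorem 6

Put $G=400K^2Dn_2B_0=4\cdot10^4K^4n_2D^3\Lambda^4$. If $N/n_1<G$, Standard Fact 1 gives $r_{\max}^{\mathbb F}<G$. Otherwise, Propositions 4 and 5 give
$$r_{\max}^{\mathbb F}\le\frac ND+2n_1s+(K+1)sD\le\frac ND+2KsD\le\frac ND+G .$$
For the last inequality of the theorem, note that $K\le D$ and $n_2\le D$. Moreover, $\ln N\le D-1$, so $\Lambda\le2D$. $\square$

### 9.6. Proof of Theorem 7

We have $K\le2+\log_2p$ and $r_{\max}^{\mathbb F}\le N/n_1\le KN/D$. By enlarging $C$, we may therefore assume that $p$ exceeds any fixed constant. Let $t=\lfloor p^{1/27}\rfloor$. It suffices to prove that
$$r_{\max}^{\mathbb F}\le\Bigl(1+O\Bigl(\frac{\ln t}t\Bigr)\Bigr)\frac ND. \tag{9}$$

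If $D\le t^2$, then $D^{13}/N\le t^{26}/p\le1/t$, and (9) follows from Theorem 6. If $D-n_1\le n_1/t$, then (9) follows from $r_{\max}^{\mathbb F}\le N/n_1$.

We now assume that $D>t^2$ and $n_1<t(D-n_1)$. Since $D-n_1\le Kn_2$, we have $D\le2tKn_2$. Together with $D\le Kn_1$, this yields
$$D^2/N\le2K^2t/p. \tag{10}$$

**A small network.** We choose an index $j$ and sizes $q_k\le n_k$ as follows.

- If $n_3\ge t$, take $j=3$ and $q=q_1=q_2=q_3=t$.
- Otherwise, let $j$ be the least index with $n_3\cdots n_j\ge t$. Take $q=q_1=q_2=n_3$, and $q_k=n_k$ for $3\le k\le j$.

For $k>j$, take $q_k=1$. In both cases,
$$q_k\le q\le t,\qquad t\le q_3\cdots q_j\le t^2,\qquad j\le3+\log_2t .$$

Consider the $K$-layer network on $\mathbb Z_q$ with supports $[q_k]$. The paths that reach the output $0$ form the set
$$\mathcal C=\Bigl\{e\in[q_1]\times\cdots\times[q_K]:\ \sum_ke_k\equiv0\pmod q\Bigr\}.$$
It has $m=q\,q_3\cdots q_j$ elements, so $qt\le m\le t^3$. Two distinct elements of $\mathcal C$ differ in at least two positions.

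Let $R_0=\sum_{e\in\mathcal C}\delta_e$. On the box $\prod_k[q_k]$, its entries depend only on the integer $\sum_ke_k$, which lies in $[jq]$. By the Vandermonde determinant, any real function on $[jq]$ is a combination of the $jq$ functions $x\mapsto\nu^x$, with $1\le \nu\le jq$. Each of these gives a real rank one tensor supported on the box. Therefore
$$\operatorname{rk}_{\mathbb R}R_0\le jq\le mj/t .$$

**Its tangent spaces.** Let $L$ be spanned by the coordinate tensors $\delta_{e'}$, where $e'$ is obtained from some $e\in\mathcal C$ by replacing one entry $e_k$ with an element of $[n_k]\setminus[q_k]$. Then $L\subset\sum_{e\in\mathcal C}\mathcal T(\delta_{e_1},\dots,\delta_{e_K})$. The index $e'$ determines $k$, and then it determines $e$. Hence $\ell=\dim L=m\sum_k(n_k-q_k)$, and
$$mD\ge\ell\ge m(D-jq)\ge mD(1-j/t).$$

**Translates.** The group $\prod_k\mathrm{GL}_{n_k}(\mathbb C)$ acts irreducibly on $V_{\mathbb C}$. By the second part of Proposition 2 and Standard Fact 2, there are real elements $\gamma_1,\dots,\gamma_s$, with $s\le N/\ell+\ell$, such that $\sum_i\gamma_iL=V_{\mathbb C}$.

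We apply Proposition 1 to the $sm$ points $\gamma_i(\delta_{e_1},\dots,\delta_{e_K})$, with $e\in\mathcal C$. Their images under $P$ add up to $\sum_i\gamma_iR_0$, whose rank is at most $smj/t$. Thus
$$r_{\max}^{\mathbb F}\le\Bigl(1+\frac jt\Bigr)sm\le\Bigl(1+\frac jt\Bigr)\Bigl(\frac1{1-j/t}+\frac{m^2D^2}N\Bigr)\frac ND .$$
By (10), $m^2D^2/N\le2K^2t^7/p=O(1/t)$. This proves (9). $\square$

### 9.7. Proof of Theorem 8

Let $q=\lceil n/3\rceil\le(n+2)/3$. The maximal rank is non-decreasing in the sizes. It therefore suffices to prove, for the format $3q\times3q\times3q$, the bound $3q^2+11q$ over $\mathbb C$ and the bound $3q^2+20q$ over $\mathbb R$.

Write each factor as $\mathbb F^3\otimes\mathbb F^{\mathbb Z_q}$. The tensor space is a direct sum of blocks $(\mathbb F^3)^{\otimes3}$ indexed by $u\in\mathbb Z_q^3$. We call a block *central* if $u_1+u_2+u_3=0$. Let $\tau$ be the cyclic shift of $\mathbb F^3$. Let $(\varphi_i)_{i\in\mathbb Z_3}$ be a Fourier basis of $\mathbb C^3$, with $\tau\varphi_i=\mathrm e(i/3)\varphi_i$ and $\overline{\varphi_i}=\varphi_{-i}$.

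Choose general real vectors $a_t,b_t,c_t\in\mathbb R^3$, for $t\in\mathbb Z_q$. For each central $u$ and each $\sigma\in\mathbb Z_3$, take the point
$$\mathbf h^{u,\sigma}=\bigl(\tau^\sigma a_{u_2}\otimes\delta_{u_1},\ \tau^\sigma b_{u_3}\otimes\delta_{u_2},\ \tau^\sigma c_{u_1}\otimes\delta_{u_3}\bigr).$$
There are $3q^2$ such points. By Standard Fact 2, spanning can be checked over $\mathbb C$.

**The blocks that are not central.** Let $v\in\mathbb Z_q^3$ satisfy $d=v_1+v_2+v_3\ne0$. Subtracting $d$ from any one coordinate of $v$ gives a central block. Inside the block $v$, the sum of the tangent spaces therefore contains
$$\mathbb C^3\otimes b\otimes c',\qquad a'\otimes\mathbb C^3\otimes c,\qquad a\otimes b'\otimes\mathbb C^3, \tag{11}$$
as well as their images under the powers of $\tau^{\otimes3}$. Here
$$(a,a',b,b',c,c')=(a_{v_2},a_{v_2-d},b_{v_3},b_{v_3-d},c_{v_1},c_{v_1-d})$$
are six independent parameters.

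For $\mu\in\mathbb Z_3$, the nine tensors $\varphi_i\otimes\varphi_j\otimes\varphi_l$ with $i+j+l=\mu$ span an eigenspace of $\tau^{\otimes3}$. It suffices to show that the projections of the spaces (11) span each eigenspace. For each $\mu$ this is a Zariski open condition on the six vectors, so one example is enough.

For $\mu=1$, take $a=b=c=\varphi_0+\varphi_1+\varphi_2$ and $a'=b'=c'=\varphi_1+\varphi_2$. A linear form $(z_{ijl})$ on the eigenspace that vanishes on the projections satisfies
$$\begin{aligned}
z_{001}+z_{022}&=0,& z_{112}+z_{121}&=0,& z_{202}+z_{211}&=0,\\
z_{100}+z_{202}&=0,& z_{112}+z_{211}&=0,& z_{220}+z_{121}&=0,\\
z_{010}+z_{220}&=0,& z_{121}+z_{211}&=0,& z_{022}+z_{112}&=0,
\end{aligned}$$
with one row for each space in (11). The middle column forces $z_{112}=z_{121}=z_{211}=0$. The right column and then the left column force the other six unknowns to vanish. The other values of $\mu$ follow by shifting the index $i$. So the sum of the tangent spaces contains every block that is not central.

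**The central blocks.** In a central block $u$, use the bases $(\tau^\sigma a_{u_2})_\sigma$, $(\tau^\sigma b_{u_3})_\sigma$ and $(\tau^\sigma c_{u_1})_\sigma$. The tangent spaces at the three points $\mathbf h^{u,\sigma}$ contain all the basis tensors with at least two equal indices. For each $i$, only the basis tensors $(i,j,l)$ and $(i,l,j)$ with $\{i,j,l\}=\mathbb Z_3$ remain.

Choose general $x,y,x',y'\in\mathbb R^3$ and add the $2q$ points
$$(0,\ x\otimes\delta_t,\ y\otimes\mathbf 1),\qquad(0,\ x'\otimes\delta_t,\ y'\otimes\mathbf 1),\qquad t\in\mathbb Z_q,$$
where $\mathbf 1$ is the all-ones vector. Their images under $P$ are zero. Modulo the blocks that are not central, their tangent spaces contribute $\mathbb C^3\otimes x\otimes y+\mathbb C^3\otimes x'\otimes y'$ to each central block separately.

On the pair $(i,j,l),(i,l,j)$, this gives the vectors $(x_jy_l,\,x_ly_j)$ and $(x'_jy'_l,\,x'_ly'_j)$, with coordinates taken in the bases above. They are independent for a general choice. The $3q^2+2q$ tangent spaces thus span the whole space.

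**The rank of the sum.** Let $R=\sum_{u,\sigma}P(\mathbf h^{u,\sigma})$, and let $a_t(i)$, $b_t(j)$, $c_t(l)$ denote coordinates in the Fourier basis. Summing over $\sigma$ keeps only the nine triples with $i+j+l=0$. Expanding the indicator of $u_1+u_2+u_3=0$ in characters of $\mathbb Z_q$ gives
$$R=\frac3q\sum_{i+j+l=0}\ \sum_{\xi\in\mathbb Z_q}(\varphi_i\otimes C_{l,\xi})\otimes(\varphi_j\otimes A_{i,\xi})\otimes(\varphi_l\otimes B_{j,\xi}),$$
where $A_{i,\xi}=\sum_ta_t(i)\,\mathrm e(\xi t/q)\,\delta_t$, and $B_{j,\xi}$ and $C_{l,\xi}$ are defined in the same way from $b_t$ and $c_t$. So $\operatorname{rk}_{\mathbb C}R\le9q$.

Complex conjugation sends the term indexed by $(i,j,l,\xi)$ to the term indexed by $(-i,-j,-l,-\xi)$. A term whose index is fixed has real factors. The other terms form conjugate pairs, each of real rank at most $4$ by Standard Fact 3. So $\operatorname{rk}_{\mathbb R}R\le18q$. Proposition 1 now gives both bounds. $\square$
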